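\documentclass{article}
\usepackage{amsfonts,amsmath,amssymb}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\N{\mathbb{N}}
\def\ee{\varepsilon}
\def\pa{\partial}
\def\dl{\delta_\ell}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\im}{Im}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\stm}[2]{\medskip\noindent{\bf #1.} {\it #2}\medskip}
\newcommand{\pf}[1]{\medskip\noindent{\bf #1.}}
\newcommand{\rf}[1]{\medskip\noindent [#1]}

\begin{document}
\title{On the regularity threshold for streamlines of two-dimensional steady Euler flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\em Abstract.} We prove that the streamlines of a planar steady Euler flow of class $C^\alpha$ without stagnation points are real-analytic if $\alpha>7-4\sqrt3$, and that this fails for every $\alpha\le 7-4\sqrt3$. In the second range we find the optimal regularity of the streamlines.

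\section{Introduction}

Let $\Omega\subset\R^2$ be an open set. By a steady flow in $\Omega$ we mean a continuous vector field $v$ which, together with some pressure $p$, satisfies the stationary Euler equation
\begin{equation}\label{euler}
\left\{\begin{array}{l}
\Div(v\otimes v)+\nabla p=0,\\
\Div v=0
\end{array}\right.
\end{equation}
in the sense of distributions. No boundary condition is imposed, and $C^\alpha(\Omega)$, $0<\alpha<1$, denotes the local H\"older space. If $v\in C^\alpha(\Omega)$, then $p\in C^\alpha(\Omega)$ by the Schauder estimates for $\Delta p=-\pa_i\pa_j(v_iv_j)$.

Locally $v=(\psi_y,-\psi_x)$ with a stream function $\psi\in C^1$. Away from the stagnation points, that is, the zeros of $v$, the trajectories of $v$ are the level curves of $\psi$. These are the streamlines. The flow satisfies {\it Bernoulli's law} if the function
$$B=p+\tfrac12|v|^2$$
is constant on each streamline. In the absence of stagnation points this is equivalent to the local energy balance $\Div(Bv)=0$.

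The streamlines can be much smoother than the flow, as any rough shear flow shows. We determine for which H\"older exponents this must happen. Put
$$\alpha_*=7-4\sqrt3=0.0717\ldots$$

\stm{Theorem 1.1}{Let $v\in C^\alpha(\Omega)$, $\alpha>\alpha_*$, be a steady flow without stagnation points. Then $v$ satisfies Bernoulli's law. Its streamlines are real-analytic curves, and the restrictions of $v$ and $p$ to each streamline are real-analytic.}

For time-dependent flows of class $C^{1,a}$, smoothness and analyticity of the particle paths are due to Chemin, [C], and Serfati, [S]. For steady flows without stagnation points Nadirashvili, [N, Theorem 1.1], proved that the streamlines are $C^\infty$ if $v\in C^1$, and analytic if $v\in C^{3,a}$. Constantin and Escher, [CE], had obtained analyticity for periodic water waves with vorticity.

The closest result to Theorem 1.1 is that of Koch and Nadirashvili, [KN, Theorem 2.1]. They prove analyticity of the streamlines for bounded solutions with $v_1\ge c>0$, but Bernoulli's law is part of their definition of a solution. They ask whether it follows from \eqref{euler}. It does for bounded $v\in W^{1,1}$, see [KN], and for $v\in C^\alpha$, $\alpha>1/3$, by the commutator estimate of Constantin, E and Titi, [CET]. Thus the known results give the conclusion of Theorem 1.1 for $\alpha>1/3$. For time-dependent flows the exponent $1/3$ in the energy balance cannot be lowered, by the theorems of Isett, [I], in dimension three and of Giri and Radu, [GR], in dimension two. The new assertion in Theorem 1.1 is that, for the planar steady flows considered here, Bernoulli's law holds far below $1/3$.

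The number $\alpha_*$ is the largest $\alpha\in(0,1)$ for which the equation
\begin{equation}\label{quad}
2\beta^2-(1+\alpha)\beta+2\alpha=0
\end{equation}
has real roots. For $0<\alpha\le\alpha_*$ denote the smaller root by
$$\beta(\alpha)=\frac{1+\alpha-\sqrt{\alpha^2-14\alpha+1}}{4}.$$
We have $2\alpha<\beta(\alpha)\le\beta(\alpha_*)=2-\sqrt3$. Below the threshold the streamlines still gain some regularity.

\stm{Theorem 1.2}{Let $v\in C^\alpha(\Omega)$, $0<\alpha\le\alpha_*$, be a steady flow without stagnation points. Then $p$ and $v/|v|$ belong to $C^{\beta(\alpha)}(\Omega)$. In particular, the streamlines are of class $C^{1,\beta(\alpha)}$.}

The next theorem shows that neither statement about the streamlines can be improved, even at $\alpha=\alpha_*$.

\stm{Theorem 1.3}{Let $0<\alpha\le\alpha_*$ and $\ee>0$. There is a steady flow in $\R^2$, $2\pi$-periodic in both variables, such that
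$$\|v-(1,-1)\|_{C^\alpha(\R^2)}+\|p\|_{C^\alpha(\R^2)}<\ee$$
and the following holds.

(i) No arc of a streamline is of class $C^{1,\beta}$ with $\beta>\beta(\alpha)$, and no streamline is twice differentiable at any point.

(ii) Bernoulli's law fails in every nonempty open set.}

Thus the answer to the question of [KN] is negative, even for H\"older continuous flows. Choffrut and Sz\'ekelyhidi, [CS], constructed bounded steady solutions by convex integration, and pointed out that the methods giving continuous time-dependent solutions do not apply to \eqref{euler}. H\"older continuous steady flows in dimension three, with a small exponent, were constructed by Enciso, Pe\~nafiel-Tom\'as and Peralta-Salas, [EPP]. We know of no earlier convex integration of continuous steady flows in the plane. Tione, [T], studied rigidity and flexibility of \eqref{euler} with constant pressure.

Here is an informal explanation of equation \eqref{quad}. An oscillation of the speed across the streamlines, of wavelength $\ee$, has amplitude at most $\ee^\alpha$ and produces a stress of order $\ee^{2\alpha}$ along the flow. Suppose that the pressure and the direction of the flow are in $C^\beta$. Then the oscillation changes along the streamlines at a rate of at most $\ee^{2\beta-1}$, so it persists over the length $\ee^{1+\alpha-2\beta}$. Hence the stress is H\"older continuous along the flow with the exponent
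\begin{equation}\label{plus}
\beta^+=\frac{2\alpha}{1+\alpha-2\beta},
\end{equation}
and an elliptic estimate returns this exponent to the pressure and the direction. The improvement stops when $\beta^+=\beta$, which is \eqref{quad}. Sections 2 and 3 turn this argument into a proof. In Section 4 we construct flows which saturate each of its steps.

\section{Steady flows in streamline coordinates}

Let $v=(u,w)\in C^\alpha$ be a steady flow near a point where $v\ne0$. After a translation, a rotation, a rescaling of $v$ and $p$, and the addition of a constant to $p$, we may assume that this point is $0$ and that $v(0)=(1,0)$, $p(0)=0$, $\psi(0)=0$. We use the von Mises coordinates $x$ and $s=\psi(x,y)$, as in [KN]. The change of variables is a $C^{1,\alpha}$ diffeomorphism near $0$, and the streamlines are the graphs $y=h(x,s)$, $s=\mathrm{const}$. Set
$$\tau=1/u,\qquad \theta=w/u,\qquad m=u+p\tau,\qquad U=(p,\theta).$$
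By \eqref{euler}, each of the forms
\begin{align*}
dy&=\theta\,dx+\tau\,ds,\\
uw\,dy-(w^2+p)\,dx&=-p\,dx+w\,ds,\\
(u^2+p)\,dy-uw\,dx&=p\theta\,dx+m\,ds
\end{align*}
is the differential of a $C^1$ function. Therefore
\begin{equation}\label{sys}
\tau_x=\theta_s,\qquad w_x=-p_s,\qquad m_x=(p\theta)_s
\end{equation}
in the sense of distributions. Let $Q_r=[-r,r]^2$ in the plane of $z=(x,s)$. After a dilation we may assume that \eqref{sys} holds in $Q_1$, and that in $Q_1$
\begin{equation}\label{norm}
\tfrac12\le u\le2,\qquad |p|,|\theta|\le1,\qquad [u]_{C^\alpha},[p]_{C^\alpha},[\theta]_{C^\alpha}\le1 .
\end{equation}

\stm{Theorem 2.1}{Assume \eqref{sys} and \eqref{norm}, with $0<\alpha\le1/10$.

(i) If $\alpha>\alpha_*$, then $B$ is independent of $x$ in $Q_1$.

(ii) If $\alpha\le\alpha_*$, then $U\in C^{\beta(\alpha)}(Q_{1/2})$.}

In this section $C$ and the constants in $O(\cdot)$ depend only on $\alpha$, unless stated otherwise. For an interval $I$ let $\av f_I(x)$ be the mean value of $f(x,\cdot)$ over $I$, and write $\dl f=f(x+\ell)-f(x)$. The stress mentioned in the introduction is measured by
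$$e_I=\av u_I-\frac1{\av\tau_I}.$$
We call a rectangle $[x,x+\ell]\times I$ {\it long} if $|I|\le\ell$. Let $N_\beta(r)\in[0,\infty]$ be the least $N$ such that
$$|U(z)-U(z')|\le N|z-z'|^\beta,\qquad |\dl e_I|\le N\ell^\beta$$
for all $z,z'\in Q_r$ and all long rectangles in $Q_r$. By \eqref{norm}, $N_\alpha(1)\le C$.

For $I=[s_1,s_2]$ put $\bar p(x)=\frac12(p(x,s_1)+p(x,s_2))$, define $\bar\theta(x)$ in the same way, and set
$$\mathcal E(x,\ell)=\dl\av m_I-\bar p(x)\,\dl\av\tau_I+\bar\theta(x)\,\dl\av w_I .$$

\stm{Lemma 2.2}{Let $\alpha\le\beta<1$ and $N=N_\beta(r)<\infty$. For every long rectangle in $Q_r$,
\begin{equation}\label{incr}
|\dl\av\tau_I|+|\dl\av w_I|\le C\big(N\ell^\beta+|\mathcal E(x,\ell)|\big),
\end{equation}
\begin{equation}\label{young}
|\mathcal E(x,\ell)|\le CN^2\ell\sum_{j\ge0,\ 2^{-j}\ell\ge|I|}(2^{-j}\ell)^{2\beta-1}.
\end{equation}}

\pf{Proof} Fix $I=[s_1,s_2]$ and write $Y=\av\tau_I$, $W=\av w_I$, $Z=\av m_I$. By \eqref{sys} these are $C^1$ functions of $x$, and $|I|Y'$, $|I|W'$, $|I|Z'$ are the increments of $\theta$, $-p$, $p\theta$ between $s_1$ and $s_2$. Hence
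\begin{equation}\label{ode}
|Y'|+|W'|\le CN|I|^{\beta-1},\qquad Z'=\bar pY'-\bar\theta W'.
\end{equation}

On a long rectangle $p$ and $\theta$ differ from $p_0=\bar p(x)$ and $\theta_0=\bar\theta(x)$ by $O(N\ell^\beta)$. So at both $x$ and $x+\ell$ we have
$$Z=\av u_I+p_0Y+O(N\ell^\beta),\qquad W=\theta_0\av u_I+O(N\ell^\beta).$$
It follows that $\mathcal E=(1+\theta_0^2)\,\dl\av u_I+O(N\ell^\beta)$. Since $\dl(1/Y)=\dl\av u_I-\dl e_I$ and $\frac12\le Y\le2$, we get \eqref{incr}.

For \eqref{young} we use the dyadic argument of Young, [Y]. Let $E(\ell)$ be the supremum of $|\mathcal E(x,\ell)|$ over $[x,x+\ell]\subset[-r,r]$. By \eqref{ode},
$$\mathcal E(x,\ell)=\int_x^{x+\ell}\big((\bar p-p_0)Y'-(\bar\theta-\theta_0)W'\big),$$
so $E(\ell)\le CN^2\ell^{2\beta}$ for $|I|\le\ell\le2|I|$. Next,
\begin{align*}
\mathcal E(x,2\ell)={}&\mathcal E(x,\ell)+\mathcal E(x+\ell,\ell)\\
&+(\dl\bar p)(x)\,(\dl Y)(x+\ell)-(\dl\bar\theta)(x)\,(\dl W)(x+\ell).
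\end{align*}
The increments of $\bar p$ and $\bar\theta$ are at most $\min\{\ell^\alpha,N\ell^\beta\}$. Hence \eqref{incr} gives, for $\ell\ge|I|$,
$$\frac{E(2\ell)}{2\ell}\le(1+C\ell^\alpha)\frac{E(\ell)}{\ell}+CN^2\ell^{2\beta-1}.$$
The product of the factors $1+C\ell^\alpha$ over a dyadic sequence of lengths $\ell\le2$ is bounded. Iterating, we obtain \eqref{young}. The lemma is proved.

\medskip

In the next three statements we assume that
$$\alpha\le\beta\le\beta_1:=\tfrac12-\tfrac34\alpha,\qquad \alpha\le\gamma\le\min\{\beta^+,\tfrac34\},$$
where $\beta^+$ is given by \eqref{plus}, and that $0<r<r+d\le1$, $N=N_\beta(r+d)<\infty$. We put
$$\omega(t)=Nt^{\alpha+\beta}+(N^2t)^\gamma .$$
Both exponents of $t$ lie in $[\alpha,3/4]$.

\stm{Lemma 2.3}{For every long rectangle in $Q_{r+d}$ we have $|\dl e_I|\le C\omega(\ell)$.}

\pf{Proof} Let $\mathcal D_j$ be the partition of $I$ into $2^j$ equal intervals. For an interval $J$ let $Y_J=\av\tau_J$, and let $Y_\pm$ be the mean values of $\tau$ over the two halves of $J$. Put
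$$c_J=\frac12\Big(\frac1{Y_+}+\frac1{Y_-}\Big)-\frac1{Y_J}=\frac{(Y_+-Y_-)^2}{2Y_+Y_-(Y_++Y_-)}.$$
Since $2^{-j}\sum_{J\in\mathcal D_j}1/Y_J\to\av u_I$ as $j\to\infty$, we have the telescoping series
$$e_I=\sum_{j\ge0}2^{-j}\sum_{J\in\mathcal D_j}c_J .$$
From $|Y_+-Y_-|\le C|J|^\alpha$ we get
$$|c_J|\le C|J|^{2\alpha},\qquad |\dl c_J|\le C|J|^\alpha\big(|\dl Y_+|+|\dl Y_-|\big).$$
As $1-2\beta\ge3\alpha/2$, Lemma 2.2 gives $|\dl Y_\pm|\le C(N\ell^\beta+N^2\ell|J|^{2\beta-1})$. Thus, with $\ee_j=2^{-j}|I|\le\ell$,
$$|\dl e_I|\le C\sum_{j\ge0}N\ell^\beta\ee_j^\alpha+C\sum_{j\ge0}\min\big\{\ee_j^{2\alpha},\,N^2\ell\,\ee_j^{\alpha+2\beta-1}\big\}.$$
The first sum is at most $CN\ell^{\alpha+\beta}$. We split the second one at $\ee_j^{1+\alpha-2\beta}=N^2\ell$. Since $\alpha+2\beta-1\le-\alpha/2$, both parts are geometric series, and their total is at most $C\min\{1,N^2\ell\}^{\beta^+}\le C(N^2\ell)^\gamma$. The lemma is proved.

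\medskip

For more regular flows the pressure and the angle of the velocity satisfy a first order elliptic system, $\nabla^\perp p=|v|^2\nabla\arg v$, see, e.g., [GLXX]. Here the product on the right is not defined, and we derive an approximate version with frozen coefficients. Given $z_0=(x_0,s_0)$, mark the values at $z_0$ by the subscript $0$, and put
$$\pa_1=\pa_x-\theta_0u_0\pa_s,\qquad \pa_2=u_0\pa_s,\qquad L_{z_0}=\pa_1^2+\pa_2^2 .$$
Let $D(z_0,t)$ be the disk with center $z_0$ and radius $t$.

\stm{Lemma 2.4}{If $z_0\in Q_r$, $t\le d/4$ and $\chi\in C_c^\infty(D(z_0,t))$, then
$$\Big|\int U\,L_{z_0}\chi\Big|\le C\omega(t)\,t^3\|\nabla^3\chi\|_\infty .$$}

\pf{Proof} Call a distribution in $D(z_0,t)$ negligible if its value on every test function $\chi$ is at most $C\omega(t)t^3\|\nabla^2\chi\|_\infty$ in modulus. Write $\equiv$ for equality up to negligible terms. A first derivative of a function of size $O(\omega(t))$ is negligible. So is a second derivative of a function of size $O(t\omega(t))$.

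Let $f=\tau-2\tau_0+\tau_0^2u$. We claim that $f_x\equiv0$. Put $x_*=x_0-3t$. If $|x-x_0|\le t$ and $I\subset[s_0-t,s_0+t]$, then $[x_*,x]\times I$ is a long rectangle in $Q_{r+d}$ of length at most $4t$. With $Y=\av\tau_I$ we have
$$\av f_I=\frac{(Y-\tau_0)^2}{Y}+\tau_0^2e_I .$$
On $[x_*,x]$ we have $|Y-\tau_0|\le Ct^\alpha$, and $|I||Y'|\le CNt^\beta$ by \eqref{ode}. Together with Lemma 2.3 this gives $|I|\,|\av f_I(x)-\av f_I(x_*)|\le Ct\omega(t)$. Hence the function
$$F(x,s)=\int_{s_0}^s\big(f(x,s')-f(x_*,s')\big)\,ds'$$
is $O(t\omega(t))$ in $D(z_0,t)$. Since $f_x=F_{xs}$, the claim follows. The first equation of \eqref{sys} now gives
\begin{equation}\label{ux}
u_x\equiv-u_0^2\theta_s .
\end{equation}

Let $\tilde p=p-p_0$, $\tilde\theta=\theta-\theta_0$. In $D(z_0,t)$ the products $(u-u_0)\tilde\theta$, $(\tau-\tau_0)\tilde p$ and $\tilde p\tilde\theta$ are $O(Nt^{\alpha+\beta})$. Since $w=\theta_0u+u_0\tilde\theta+(u-u_0)\tilde\theta$, the second equation of \eqref{sys} gives $p_s\equiv-\theta_0u_x-u_0\theta_x$. By the first equation, the third one can be written as
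$$(u+\tilde p\tau)_x=\theta_0p_s+(\tilde p\tilde\theta)_s ,$$
so $u_x+\tau_0p_x\equiv\theta_0p_s$. Eliminating $u_x$ by \eqref{ux}, we obtain
$$\pa_1p\equiv u_0^2\,\pa_2\theta,\qquad \pa_2p\equiv-u_0^2\,\pa_1\theta .$$
Hence $L_{z_0}p$ and $L_{z_0}\theta$ are sums of first derivatives of negligible distributions. The lemma is proved.

\stm{Proposition 2.5}{If $z_0,z_1\in Q_r$ and $\ell=|z_1-z_0|$, then
$$|U(z_1)-U(z_0)|\le C\big(\omega(\ell)+\ell/d\big).$$}

\pf{Proof} There are linear coordinates, with distortion bounded by \eqref{norm}, in which $L=L_{z_0}$ is the Laplacian. Take a smooth function $\varphi$ with integral $1$ which is radial in these coordinates and is supported in an ellipse contained in $D(0,1)$. Let $\varphi_t=t^{-2}\varphi(\cdot/t)$. The function $\varphi-\varphi_{1/2}$ is radial and has integral $0$. Therefore it equals $L\chi$ with $\chi\in C_c^\infty(D(0,1))$, and we may assume $\|\chi\|_{C^4}\le C$. Then $\varphi_t-\varphi_{t/2}=L(\chi(\cdot/t))$.

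Let $U_t=U*\varphi_t$, $t\le t_0=d/4$, and let $z\in[z_0,z_1]$. The coefficients of $L$ and $L_z$ differ by $O(\ell^\alpha)$, and $|U-U(z)|\le Nt^\beta$ in $D(z,t)$. We apply Lemma 2.4 at $z$ to the function $\chi((z-\cdot)/t)$ and to its first derivatives. This gives
$$|U_t-U_{t/2}|(z)+t|\nabla(U_t-U_{t/2})|(z)\le C\big(\omega(t)+N\ell^\alpha t^\beta\big).$$
Also $|\nabla U_{t_0}|\le C/d$, and $U_t\to U$ as $t\to0$. Summing over $t=2^{-j}t_0$, $j\ge0$, we get
$$|U(z_1)-U(z_0)|\le\frac{C\ell}d+C\sum_t\min\Big\{1,\frac\ell t\Big\}\big(\omega(t)+N\ell^\alpha t^\beta\big).$$
All exponents of $t$ in the last factor lie in $[\alpha,3/4]$, so the sum is at most $C\omega(\ell)$. The proposition is proved.

\pf{Proof of Theorem 2.1} Call an exponent $\beta$ good if $N_\beta(r)<\infty$ for all $r<1$. The exponent $\alpha$ is good, and a positive exponent smaller than a good one is good. By Lemma 2.3 and Proposition 2.5, if $\beta\in[\alpha,\beta_1]$ is good, then so is
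$$S(\beta)=\min\{\alpha+\beta,\ \beta^+,\ \tfrac34\}.$$
The function $S$ is continuous, and
\begin{equation}\label{gain}
\beta^+-\beta=\frac{2\beta^2-(1+\alpha)\beta+2\alpha}{1+\alpha-2\beta}.
\end{equation}

(i) Let $\alpha>\alpha_*$. By \eqref{gain}, $S(\beta)-\beta$ has a positive lower bound on $[\alpha,\beta_1]$. After finitely many steps we find that $\beta_1$ is good. Since $\beta_1^+=4/5$, the exponent $\beta=S(\beta_1)=\frac12+\frac\alpha4$ is good as well.

Apply Lemma 2.2 with this $\beta$. Now $2\beta>1$, so \eqref{young} gives $|\mathcal E|\le CN^2\ell^{2\beta}$ uniformly in $I$. Let $I$ shrink to a point. In each $Q_r$, $r<1$, with constants depending on $N_\beta(r)$, we obtain
$$\dl m-p\,\dl\tau+\theta\,\dl w=O(\ell^{2\beta}),\qquad |\dl\tau|+|\dl w|+|\dl m|=O(\ell^\beta).$$
The Bernoulli function is a smooth function of $(\tau,w,m)$ for $\tau>0$, with differential
$$dB=u\,(dm-p\,d\tau+\theta\,dw).$$
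By Taylor's formula $\dl B=O(\ell^{2\beta})$. Hence $B$ is independent of $x$.

(ii) Let $\alpha\le\alpha_*$. Then $\beta(\alpha)<\beta_1$, and $S(\beta)>\beta$ on $[\alpha,\beta(\alpha))$. So every $\beta$ in this interval is good. It remains to bound $N_\beta(1/2)$ independently of $\beta$.

Take $\gamma=\beta$ and $N=N_\beta(r+d)$, where $r+d\le3/4$. Consider the increments over a distance $\ell$ which enter the definition of $N_\beta(r)$. Let $c\in(0,1)$. For $\ell\le cd$, Lemma 2.3 and Proposition 2.5 bound them by
$$C\big(c^\alpha N+N^{2\beta}+1/d\big)\ell^\beta .$$
For $\ell>cd$ they are at most $C\le C\ell^\beta/(cd)$. We fix $c=c(\alpha)$ small and use Young's inequality, noting that $2\beta<3/5$. This yields
$$N_\beta(r)\le\tfrac14N_\beta(r+d)+C/d .$$
Iterating along $r_j=\frac34-2^{-j-2}$, we get $N_\beta(1/2)\le4^{-n}N_\beta(3/4)+C$ for all $n$. Thus $N_\beta(1/2)\le C$, and we let $\beta\to\beta(\alpha)$. The theorem is proved.

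\section{Regularity of streamlines}

In this section we prove Theorems 1.1 and 1.2. The step from Bernoulli's law to analyticity is due to Koch and Nadirashvili, [KN]. For H\"older continuous flows it has a short proof by the parameter method of Angenent, [A], see also [CE]. We include it for completeness.

\stm{Proposition 3.1}{Let $v\in C^\alpha(\Omega)$, $\alpha>0$, be a steady flow without stagnation points which satisfies Bernoulli's law. Then the streamlines, and the restrictions of $v$ and $p$ to them, are real-analytic.}

\pf{Proof} We use the coordinates of Section 2 near an arbitrary point. Then $h\in C^{1,\alpha}(Q_1)$, $\nabla h=(\theta,\tau)$, and $B=B(s)$ is in $C^\alpha$. The equation $w_x+p_s=0$ reads
$$\Div\big(F(\nabla h)+(0,B(s))\big)=0,\qquad F(\zeta)=\Big(\frac{\zeta_1}{\zeta_2},\,-\frac{1+\zeta_1^2}{2\zeta_2^2}\Big).$$
For $\zeta_2>0$ the Jacobian matrix $F'(\zeta)$ is symmetric, with first entry $1/\zeta_2$ and determinant $\zeta_2^{-4}$. So it is positive definite.

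Let $D=D(0,1)$, and let $\chi\in C_c^\infty(D)$ be equal to $1$ near $0$. For small $t$ the map $(x,s)\mapsto(x+t\chi(x,s),s)$ is a diffeomorphism of $D$ which preserves $s$. Denote its Jacobian matrix by $J_t$, and let $h_t(x,s)=h(x+t\chi(x,s),s)$. Changing variables, we find
$$\Div A_t(\nabla h_t)=0,\qquad A_t(\zeta)=(\det J_t)\,J_t^{-1}\big(F(J_t^{-\top}\zeta)+(0,B(s))\big).$$
Let $X$ be the space of functions in $C^{1,\alpha/2}(\bar D)$ which vanish on $\pa D$, and let $\Delta^{-1}$ be the inverse of the Dirichlet Laplacian. The map
$$(t,g)\mapsto\Delta^{-1}\Div A_t(\nabla h+\nabla g)$$
is real-analytic from a neighborhood of $0$ in $\R\times X$ to $X$. Its derivative in $g$ at $0$ is $\Delta^{-1}\Div(F'(\nabla h)\nabla\,\cdot\,)$. This operator is invertible, since the Dirichlet problem for a uniformly elliptic equation $\Div(A\nabla g)=\Div f$ with $A,f\in C^{\alpha/2}(\bar D)$ has a unique solution in $X$, [GT, Theorem 8.34].

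Since $h_t-h\to0$ in $X$ as $t\to0$, the analytic implicit function theorem shows that $t\mapsto h_t-h\in X$ is analytic for small $t$. For small $s$ we have $h_t(0,s)=h(t,s)$ and $\nabla h_t(0,s)=\nabla h(t,s)$. So $h$ and $\nabla h$ are analytic in $x$, and hence so are $v$ and $p=B(s)-|v|^2/2$. The proposition is proved.

\pf{Proof of Theorem 1.1} Decreasing $\alpha$ if necessary, we may assume $\alpha_*<\alpha\le1/10$. By Theorem 2.1(i), $B$ is locally constant on the streamlines. It remains to apply Proposition 3.1.

\pf{Proof of Theorem 1.2} The passage to the coordinates $(x,s)$ is bi-Lipschitz. By Theorem 2.1(ii), $p$ and $v/|v|=(1,\theta)/\sqrt{1+\theta^2}$ are in $C^{\beta(\alpha)}$ near each point. The streamlines are the graphs of $h(\cdot,s)$, and $h_x=\theta$. The theorem is proved.

\section{Steady flows with rough streamlines}

In this section we prove Theorem 1.3. We use an iteration of the type introduced by Nash, [Na], and adapted to the Euler equation by De Lellis and Sz\'ekelyhidi, [DS]. Each stage adds two waves. The first is oblique to the flow and bends the streamlines. The second is a shear wave with a much higher frequency and a much larger amplitude.

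We return to the physical coordinates $z=(x,y)$. Let $P$ be a vector field and $M$ a field of symmetric matrices, such that $P$ and the rows of $M$ are curl free. If
\begin{equation}\label{incl}
M=P\otimes P+p\,\mathrm{Id},
\end{equation}
then $v=(P_2,-P_1)$ and $p$ solve \eqref{euler}. Indeed, $\Div v=0$, and the rows of $v\otimes v+p\,\mathrm{Id}$ are $(M_{22},-M_{12})$ and $(-M_{12},M_{11})$.

We work near the point $V^0=(P^0,M^0)$, where $P^0=(1,1)$ and $M^0=P^0\otimes P^0$. For $V=(P,M)$ near $V^0$ put
$$q=\frac{P_1}{P_2},\qquad g(P)=\frac{P_1}{P_2}-\frac{P_2}{P_1},$$
$$R=\frac{M_{12}}{P_1P_2}-1,\qquad \sigma=M_{11}-M_{22}-M_{12}\,g(P).$$
Then \eqref{incl} holds for some $p$ if and only if $R=\sigma=0$. The functions $q,R,\sigma$ are holomorphic and Lipschitz in a fixed complex neighborhood of $V^0$.

Let $\Sigma_\rho=\{z\in\C^2:|\im x|<\rho,\ |\im y|<\rho\}$, and let $\|\cdot\|_\rho$ be the supremum norm on $\Sigma_\rho$. A {\it pair on} $\Sigma_\rho$ consists of holomorphic functions $\psi,\Phi$, real on $\R^2$, such that $\psi-x-y$ is $2\pi$-periodic in $x$ and $y$, and $\Phi$ is the sum of a quadratic polynomial and a $2\pi$-periodic function. With a pair we associate $V=(\nabla\psi,\nabla^2\Phi)$ and the functions $q,R,\sigma$. Primes refer to a second pair.

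Below, $C$ and the constants in $O(\cdot)$ are absolute, and $\kappa>0$ is an absolute constant which is small compared with them. A pair is {\it admissible} if $\|V-V^0\|_\rho\le\kappa$.

The oblique wave makes $\sigma$ exponentially small. We absorb the errors into its amplitude, following an idea of K\"all\'en, [K], and iterate finitely many times on shrinking complex domains, as in Neishtadt's averaging method, [Ne].

\stm{Lemma 4.1}{Let $(\psi,\Phi)$ be an admissible pair on $\Sigma_\rho$. Let $0<\eta\le\kappa$, $\|\sigma\|_\rho\le\kappa\eta^2$, and let $\nu\in\N$, $\kappa\nu\rho\ge3$. Then there is a pair on $\Sigma_{1/\nu}$ such that
$$\|V'-V\|_{1/\nu}\le C\eta,\qquad \|\sigma'\|_{1/\nu}\le2^{-\kappa\nu\rho},$$
$$|q'-q-\eta\cos\nu x|\le\eta/10\quad\mbox{on }\R^2 .$$}

\pf{Proof} Put $\ee=1/\nu$. We look for the new pair in the form
$$\psi'=\psi+\eta\ee\,a(z)\sin\nu x,\qquad \Phi'=\Phi-\tfrac14\eta^2x^2+\eta\ee^2G(z,\nu x).$$
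Here $G(z,t)$ is $2\pi$-periodic in $t$ with zero mean, so it is determined by $H=G_{tt}$. We treat $t$ as an independent variable in the strip $|\im t|<1$ and substitute $t=\nu x$ at the end. In this proof $\av\cdot$ is the mean value over a period in $t$. We have
$$P'=P+\eta X,\qquad M_{12}'=M_{12}+\eta J,$$
$$M_{11}'-M_{22}'=M_{11}-M_{22}-\tfrac12\eta^2+\eta(H+K),$$
where
$$X=(a\cos t,0)+\ee\sin t\,\nabla a,\qquad J=\ee G_{yt}+\ee^2G_{xy},$$
$$K=2\ee G_{xt}+\ee^2(G_{xx}-G_{yy}).$$
Define $\mathcal Q$ by $g(P+\eta X)=g(P)+\eta\nabla g(P)\cdot X+\eta^2\mathcal Q$. Then $\sigma'=\eta\Lambda+\eta^2\Gamma$, with
\begin{align*}
\Lambda&=H+K-Jg(P)-M_{12}\nabla g(P)\cdot X,\\
\Gamma&=\eta^{-2}\sigma-\tfrac12-J\,\nabla g(P)\cdot X-(M_{12}+\eta J)\mathcal Q .
\end{align*}
The functions $H,K,J,X$ have zero mean in $t$, so $\av\Lambda=0$.

Write $a=1+a_1$, $H=2a\cos t+H_1$ and $\xi=(a_1,H_1)$. Let $\mathcal X_r$ be the complex Banach space of such $\xi$, where $a_1$ and $H_1$ are periodic, bounded and holomorphic on $\Sigma_r$ and on $\Sigma_r\times\{|\im t|<1\}$ respectively, and $\av{H_1}=0$. The norm is the larger of the two supremum norms. Put
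$$\mathcal F(\xi)=(\mathcal F_1,\mathcal F_2)=\big(\av\Gamma,\ \Lambda+\eta(\Gamma-\av\Gamma)\big),$$
so that
\begin{equation}\label{res}
\sigma'=\eta^2\mathcal F_1+\eta\mathcal F_2 .
\end{equation}

Let $d=\ee/\kappa$, $d<r\le\rho$, and $\|\xi\|_{\mathcal X_r}<1/10$. Then $G$ and $G_t$ are $O(1)$. By the Cauchy estimates, $\ee\nabla a$, $\ee\nabla G_t$ and $\ee^2\nabla^2G$ are $O(\kappa)$ for $z\in\Sigma_{r-d}$. At $P^0$ we have $g=0$, $\pa g/\pa P_1=2$ and $\pa^2g/\pa P_1^2=-2$. Hence, for $z\in\Sigma_{r-d}$,
$$\mathcal Q=-a^2\cos^2t+O(\kappa),\qquad \Gamma=a^2\cos^2t-\tfrac12+O(\kappa),\qquad \Lambda=H_1+O(\kappa).$$
Therefore
$$T(\xi):=\xi-\mathcal F(\xi)=(-\tfrac12a_1^2,\,0)+O(\kappa).$$
For small $\kappa$, the map $T$ sends the ball of radius $1/10$ in $\mathcal X_r$ holomorphically into the ball of radius $1/100$ in $\mathcal X_{r-d}$. By the Cauchy estimate along complex lines, its Lipschitz constant on the ball of radius $1/20$ is less than $1/2$. It commutes with restriction to smaller domains, and it preserves the property of being real for real arguments.

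Let $\xi_0=0$ and $\xi_{j+1}=T(\xi_j)\in\mathcal X_{\rho-(j+1)d}$. By induction, $\mathcal F(\xi_j)=\xi_j-\xi_{j+1}$ has norm at most $2^{-j}/100$ in $\mathcal X_{\rho-(j+1)d}$. We use $\xi_n$ with $n=\lfloor\kappa\nu\rho\rfloor-2$ to define the new pair. Then $\rho-(n+1)d\ge d\ge1/\nu$, and $|\im\nu x|<1$ on $\Sigma_{1/\nu}$. By \eqref{res},
$$\|\sigma'\|_{1/\nu}\le2^{-n-3}\le2^{-\kappa\nu\rho}.$$
The bound on $V'-V$ follows from the estimates of $a$ and $G$ above. Finally, $q'-q=\eta(a\cos t+O(\kappa))$ and $|a-1|\le1/100$. The lemma is proved.

\medskip

The shear wave reduces $R$, and changes $\sigma$ and the direction of the flow only slightly.

\stm{Lemma 4.2}{Let $(\psi,\Phi)$ be an admissible pair on $\Sigma_{1/\nu}$. Let $0<\mu\le\kappa$, $0<\hat\mu\le\mu/2$, $\|R-\mu^2\|_{1/\nu}\le\mu^2/4$, and let $\lambda\in\N$, $\lambda\ge2\nu$. Then there is a pair on $\Sigma_{1/\lambda}$ such that $\|V'-V\|_{1/\lambda}\le C\mu$ and
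$$\|R'-\hat\mu^2\|_{1/\lambda}+\|\sigma'-\sigma\|_{1/\lambda}+\|q'-q\|_{1/\lambda}\le C\mu\nu/\lambda .$$}

\pf{Proof} The values of $R-\hat\mu^2$ lie within $\mu^2/2$ of $\mu^2$. So
$$A=\Big(\frac{2(R-\hat\mu^2)}{1+\hat\mu^2}\Big)^{1/2}$$
is holomorphic and periodic on $\Sigma_{1/\nu}$, real on $\R^2$, and $|A|\le2\mu$. With $t=\lambda\psi(z)$ put
$$\psi'=\psi+\frac A\lambda\sin t,\qquad \Phi'=\Phi-\frac{1+\hat\mu^2}{\lambda^2}\Big(2A\cos t+\frac{A^2}8\cos2t\Big).$$
The added terms are periodic, since $\lambda\in\N$. On $\Sigma_{1/\lambda}$ we have $|\im t|\le3$, because $\psi$ is real on $\R^2$ and $P$ is close to $(1,1)$. The Cauchy estimates give there
$$|\nabla A|\le C\mu\nu,\qquad |\nabla^2A|\le C\mu\nu^2,\qquad |\nabla^2\psi|\le C\nu .$$
Hence $V'=(\hat P,\hat M)+O(\mu\nu/\lambda)$, where
$$\hat P=(1+A\cos t)P,\qquad \hat M=M+(1+\hat\mu^2)\big(2A\cos t+\tfrac12A^2\cos2t\big)P\otimes P .$$
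The functions $q$ and $g$ are homogeneous of degree $0$ in $P$, and $P_1^2-P_2^2=P_1P_2\,g(P)$. So $q$ and $\sigma$ take the same values at $(\hat P,\hat M)$ as at $(P,M)$. Since $1+R=(1+\hat\mu^2)(1+A^2/2)$, we also have
$$\frac{\hat M_{12}}{\hat P_1\hat P_2}=(1+\hat\mu^2)\,\frac{1+\frac12A^2+2A\cos t+\frac12A^2\cos2t}{(1+A\cos t)^2}=1+\hat\mu^2 .$$
The estimates now follow from the Lipschitz continuity of $q,R,\sigma$. The lemma is proved.

\pf{Proof of Theorem 1.3} Put
$$b=\frac{\beta(\alpha)}{2\alpha}=\frac1{1+\alpha-2\beta(\alpha)} .$$
Then $1<b<2$, and \eqref{quad} becomes
\begin{equation}\label{b}
4\alpha b^2-(1+\alpha)b+1=0 .
\end{equation}
With a small absolute constant $c>0$ define
$$\lambda_k=\lceil\exp(b^k-k^2)\rceil,\qquad \nu_k=2^k\lambda_{k-1},\qquad \mu_k=k^{-2}\lambda_k^{-\alpha},\qquad \eta_k=c\mu_k^2 .$$
From now on, asymptotic relations as $k\to\infty$ may depend on $\alpha$. We have $\nu_k=o(\lambda_k)$ and $\mu_{k+1}=o(\mu_k)$. By \eqref{b},
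\begin{align*}
\log\frac{\mu_k\nu_k}{\lambda_k\eta_{k+1}^2}&=4\alpha\log\lambda_{k+1}-(1+\alpha)\log\lambda_k+\log\lambda_{k-1}+O(k)\\
&=-3\alpha k^2+O(k).
\end{align*}
It is the term $-k^2$ in the definition of $\lambda_k$ that lets us reach the exponent $\alpha$ itself. Using also $b<2$, we obtain
\begin{equation}\label{par}
\mu_k\nu_k/\lambda_k=o(\eta_{k+1}^2),\qquad 2^{-\kappa2^k}=o(\eta_{k+1}^2).
\end{equation}

Take $k_0$ large. We construct admissible pairs $(\psi_k,\Phi_k)$ on $\Sigma_{1/\lambda_k}$, $k\ge k_0$, such that
\begin{equation}\label{ind}
\|R_k-\mu_{k+1}^2\|_{1/\lambda_k}+\|\sigma_k\|_{1/\lambda_k}\le\kappa\eta_{k+1}^2 .
\end{equation}
We start with $\psi_{k_0}=x+y$ and $\Phi_{k_0}=\frac12(1+\mu_{k_0+1}^2)(x+y)^2$, for which the left side of \eqref{ind} vanishes.

Given $(\psi_{k-1},\Phi_{k-1})$, apply Lemma 4.1 with $\rho=1/\lambda_{k-1}$, $\eta=\eta_k$ and $\nu=\nu_k$. Mark the resulting pair by a tilde. If $c$ is small, then
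$$\|\tilde R_k-\mu_k^2\|_{1/\nu_k}\le C\eta_k\le\mu_k^2/4,\qquad \|\tilde\sigma_k\|_{1/\nu_k}\le2^{-\kappa2^k}.$$
Now apply Lemma 4.2 with $\mu=\mu_k$, $\hat\mu=\mu_{k+1}$, $\nu=\nu_k$ and $\lambda=\lambda_k$. This defines $(\psi_k,\Phi_k)$, and \eqref{par} gives \eqref{ind}. Moreover,
$$\|V_k-V_{k-1}\|_{1/\lambda_k}\le C\mu_k .$$
Every pair met in the construction stays within $C\sum_{k>k_0}\mu_k$ of $V^0$ on its domain. So all of them are admissible if $k_0$ is large.

By the Cauchy estimate and interpolation,
$$\|V_k-V_{k-1}\|_{C^\alpha(\R^2)}\le C\mu_k\lambda_k^\alpha=Ck^{-2}.$$
Thus $V_k$ converges in $C^\alpha(\R^2)$ to a periodic field $V=(P,M)$ with $\|V-V^0\|_{C^\alpha}\le C/k_0$. The field $P$ and the rows of $M$ are curl free, and $R=\sigma=0$ by \eqref{ind}. Hence $v=(P_2,-P_1)$ is a steady flow with pressure $p=M_{11}-P_1^2$. It satisfies the required bound when $k_0$ is large.

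We now prove (i). Each streamline is a graph $y=Y(x)$, $x\in\R$, with $Y'=-q(x,Y)$ and $|q|\le2$. By Lemmas 4.1 and 4.2 and by \eqref{par}, on $\R^2$ we have
$$|\tilde q_k-q_{k-1}-\eta_k\cos\nu_kx|\le\eta_k/10,\qquad |q_k-\tilde q_k|\le\eta_{k+1}^2 .$$
Since $\sum_{j>k}\eta_j=o(\eta_k)$, it follows that for large $k$
\begin{equation}\label{osc}
|q-\tilde q_{k-1}-\eta_k\cos\nu_kx|\le\eta_k/5 .
\end{equation}
The function $\tilde q_{k-1}$ is bounded and holomorphic on $\Sigma_{1/\nu_{k-1}}$, so $|\nabla\tilde q_{k-1}|\le C\nu_{k-1}$ on $\R^2$. By \eqref{par},
$$\frac{\nu_{k-1}}{\nu_k}\le\frac{\nu_{k-1}}{\lambda_{k-1}}\le\frac{\eta_k^2}{\mu_{k-1}}=o(\eta_k).$$
So along a streamline $\tilde q_{k-1}$ varies by $o(\eta_k)$ between two consecutive points $x_j=j\pi/\nu_k$. Then \eqref{osc} gives
\begin{equation}\label{rough}
|Y'(x_{j+1})-Y'(x_j)|\ge\eta_k
\end{equation}
for all large $k$, all integers $j$ and all streamlines. On the other hand,
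$$\lim_{k\to\infty}\frac{\log(1/\eta_k)}{\log\nu_k}=2\alpha b=\beta(\alpha),$$
so $\eta_k\nu_k^\beta\to\infty$ for every $\beta>\beta(\alpha)$. By \eqref{rough}, $Y'$ is not of class $C^\beta$ on any interval. If $Y'$ were differentiable at a point $x$, the left side of \eqref{rough} would be $O(1/\nu_k)$ for the index $j$ with $x\in[x_j,x_{j+1}]$. This is impossible, since $\eta_k\nu_k\to\infty$.

Finally, if Bernoulli's law held in some nonempty open set, the streamlines would be analytic there by Proposition 3.1. This contradicts (i). The theorem is proved.

\bigskip
\centerline{REFERENCES}

\rf{A} S. Angenent, {\it Nonlinear analytic semiflows,} Proc. Roy. Soc. Edinburgh Sect. A 115 (1990), 91--107.

\rf{C} J.-Y. Chemin, {\it Perfect Incompressible Fluids,} Clarendon Press, Oxford, 1998.

\rf{CS} A. Choffrut, L. Sz\'ekelyhidi Jr., {\it Weak solutions to the stationary incompressible Euler equations,} SIAM J. Math. Anal. 46 (2014), 4060--4074.

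\rf{CE} A. Constantin, J. Escher, {\it Analyticity of periodic traveling free surface water waves with vorticity,} Ann. of Math. 173 (2011), 559--568.

\rf{CET} P. Constantin, W. E, E.S. Titi, {\it Onsager's conjecture on the energy conservation for solutions of Euler's equation,} Comm. Math. Phys. 165 (1994), 207--209.

\rf{DS} C. De Lellis, L. Sz\'ekelyhidi Jr., {\it Dissipative continuous Euler flows,} Invent. Math. 193 (2013), 377--407.

\rf{EPP} A. Enciso, J. Pe\~nafiel-Tom\'as, D. Peralta-Salas, {\it Steady 3d Euler flows via a topology-preserving convex integration scheme,} arXiv:2501.13632.

\rf{GT} D. Gilbarg, N.S. Trudinger, {\it Elliptic Partial Differential Equations of Second Order,} 2nd ed., Springer, 1983.

\rf{GR} V. Giri, R.-O. Radu, {\it The Onsager conjecture in 2D: a Newton--Nash iteration,} Invent. Math. 238 (2024), 691--768.

\rf{GLXX} C. Gui, Q. Li, C. Xie, H. Xu, {\it Pressure estimates and classifications for steady $H^1_{\rm loc}$-solutions to two-dimensional incompressible Euler equations,} arXiv:2609.32647.

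\rf{I} P. Isett, {\it A proof of Onsager's conjecture,} Ann. of Math. 188 (2018), 871--963.

\rf{K} A. K\"all\'en, {\it Isometric embedding of a smooth compact manifold with a metric of low regularity,} Ark. Mat. 16 (1978), 29--50.

\rf{KN} H. Koch, N. Nadirashvili, {\it Partial analyticity and nodal sets for nonlinear elliptic systems,} arXiv:1506.06224.

\rf{N} N. Nadirashvili, {\it On stationary solutions of two-dimensional Euler equation,} Arch. Ration. Mech. Anal. 209 (2013), 729--745; arXiv:1206.5312.

\rf{Na} J. Nash, {\it $C^1$ isometric imbeddings,} Ann. of Math. 60 (1954), 383--396.

\rf{Ne} A.I. Neishtadt, {\it The separation of motions in systems with rapidly rotating phase,} J. Appl. Math. Mech. 48 (1984), 133--139.

\rf{S} P. Serfati, {\it Structures holomorphes \`a faible r\'egularit\'e spatiale en m\'ecanique des fluides,} J. Math. Pures Appl. 74 (1995), 95--104.

\rf{T} R. Tione, {\it Rigidity of shear flows of the Euler equations in the plane,} arXiv:2603.03153.

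\rf{Y} L.C. Young, {\it An inequality of the H\"older type, connected with Stieltjes integration,} Acta Math. 67 (1936), 251--282.

\end{document}
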